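\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\OO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cD{\mathcal{D}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cN{\mathcal{N}}
\def\LL{\mathbb{L}}

\begin{document}
\title{The Torsion Bundle Conjecture for paracanonical curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Torsion Bundle Conjecture of Chiodo, Eisenbud, Farkas and Schreyer in every genus and every level. Let $\eta$ be a line bundle of order $\ell$ on a general curve $C$ of genus $g$. For $1\leq k\leq \ell-2$, the module of sections of $\eta^{\otimes k}$ with respect to $K_C\otimes\eta$ has a natural resolution, unless $\ell=2k+1$ and $g=6,10,18,34,\ldots$. In those cases there is exactly one extra syzygy. It follows that, apart from these exceptions, the associated virtual divisors on $\cR_{g,\ell}$ are effective. The proof reduces the Koszul complex to a problem about cycles in a simplex and ends with a count of necklaces modulo $2$.
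\end{abstract}
\maketitle

Let $\cR_{g,\ell}$ be the moduli space of pairs $[C,\eta]$, where $C$ is a smooth complex curve of genus $g$ and $\eta$ is a line bundle of order $\ell$. Set $L:=K_C\otimes\eta$. Each power of $\eta$ gives a graded $\mathrm{Sym}\,H^0(C,L)$-module
$$\Gamma_C(\eta^{\otimes k},L):=\bigoplus_{q\in\ZZ}H^0(C,\eta^{\otimes k}\otimes L^{\otimes q}),$$
with Betti numbers $b_{p,q}=\dim K_{p,q}(C;\eta^{\otimes k},L)$. Its resolution is \emph{natural} if no diagonal $p+q=\mathrm{const}$ of the Betti table contains two non-zero entries.

Chiodo, Eisenbud, Farkas and Schreyer \cite{CEFS} state two conjectures about these modules. The Prym-Green Conjecture concerns the ring $k=0$, and by duality the case $k=\ell-1$. It was proved in odd genus by Farkas and Kemeny \cite{FK1}, \cite{FK2}. In level $2$ it fails for $g=8$ and $g=16$, see \cite{CFVV}, \cite{T}, and it holds in the other even genera up to $30$, see \cite{CEFS}, \cite{PW}. The second conjecture covers all remaining values of $k$.

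\vskip 3pt
\noindent{\bf Torsion Bundle Conjecture} (\cite[Conjecture B]{CEFS}){\bf .} \emph{Suppose that $g\geq 4$ is even, $1\leq k\leq\ell-2$, and $[C,\eta]\in\cR_{g,\ell}$ is general. Then $K_{\frac g2-1,1}(C;\eta^{\otimes k},L)$ is one-dimensional if
\begin{equation}\label{exceptions}
\eta^{\otimes(2k+1)}\cong\OO_C,\qquad g\equiv 2 \bmod 4,\qquad \binom{g-3}{\frac g2-1}\ \text{is odd},
\end{equation}
and it is zero otherwise.}
\vskip 3pt

The conditions (\ref{exceptions}) say that $\ell=2k+1$ and $g=2^a+2$ with $a\geq 2$. It is shown in \cite[\S4]{CEFS} that they force an extra syzygy, because the relevant Koszul matrix is then skew-symmetric of odd size. That paper also checks the conjecture by computer for $g\leq16$ and small level, and proves naturality when $\eta^{\otimes k}$ is replaced by a \emph{general} line bundle of degree $0$. Statements for a general twist belong to the Minimal Resolution Conjecture for points on curves, for which see \cite{FMP} and \cite{FL}. They do not decide what happens at a prescribed torsion point.

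We prove the conjecture, together with its easier counterpart in odd genus.

\begin{theorem}\label{main}
Let $g\geq3$, $\ell\geq 3$ and $1\leq k\leq\ell-2$, and let $[C,\eta]\in\cR_{g,\ell}$ be general.
\begin{enumerate}
\item If $\ell=2k+1$ and $g=2^a+2$ with $a\geq2$, then $b_{\frac g2-1,1}=b_{\frac g2-2,2}=1$, and every other diagonal of the Betti table of $\Gamma_C(\eta^{\otimes k},K_C\otimes\eta)$ has at most one non-zero entry.
\item In all other cases the resolution of $\Gamma_C(\eta^{\otimes k},K_C\otimes\eta)$ is natural. For even $g$ it is pure.
\end{enumerate}
\end{theorem}

Together with formula (\ref{euler}) below, this determines all the Betti numbers. The cases $k=0$ and $k=\ell-1$ are beyond our method, and we prove nothing about the Prym-Green Conjecture in even genus.

The conjecture was made with the birational geometry of $\cR_{g,\ell}$ in mind. For $g=2i+2$ consider the locus
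$$\cD_{g,\ell}:=\bigl\{[C,\eta]\in\cR_{g,\ell}:K_{i,1}(C;\eta^{\otimes(\ell-2)},K_C\otimes\eta)\neq0\bigr\}.$$
It is the degeneracy locus of a map between vector bundles of equal rank, and its virtual class is computed in \cite[Theorem 0.7]{CEFS}. Theorem \ref{main} decides exactly when this map is generically invertible.

\begin{corollary}
Let $g\geq4$ be even and $\ell\geq3$. Then $\cD_{g,\ell}=\cR_{g,\ell}$ if and only if $\ell=3$ and $g=2^a+2$ with $a\geq2$. In every other case the class $[\overline{\cD}_{g,\ell}]^{\mathrm{virt}}$ is effective.
\end{corollary}

We outline the proof for $g=2n+2$. We degenerate $C$ to a curve of genus $2$ with $2n$ pairs of points identified. A syzygy then gives two cycles in the simplex with vertex set $\ZZ/2n$, whose coefficients on each $n$-element face $I$ have a prescribed ratio $h_I$. After a further degeneration $h_I=\pm1$, according to the half of the circle $\ZZ/2n$ in which the sum of the elements of $I$ lies. Syzygies can survive only on the faces where the two halves meet. This proves the theorem unless $\ell=2k+1$ and $n$ is even.

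The remaining case is the heart of the matter. It includes level $3$ in every genus $g\equiv2\bmod4$, and the answer depends on the odd part $d$ of $n$. We show that the surviving syzygies correspond to the necklaces with $2d$ beads in which opposite beads have opposite colours. For $d=1$ there is one such necklace, which accounts for the extra syzygy. For $d>1$ we compute the first-order obstruction to deforming these syzygies. Modulo $2$ it is the adjacency operator of the $d$-dimensional cube, and this is invertible because $d$ is odd.

Three ingredients have earlier sources. Embedding a kernel bundle in a sum of line bundles by evaluating at points is a technique of Green and Lazarsfeld, see \cite{L}, also used in \cite{FMP}. The simplicial complexes of Section 3 are sum complexes in the sense of Linial, Meshulam and Rosenthal \cite{LMR}, who studied them by Fourier analysis. The use of two isotropic subspaces in Section 4 follows Mumford \cite{M}.

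\vskip 3pt
\noindent{\bf Structure of the paper.} Section 1 treats limits of syzygies at the boundary of $\cR_{g,\ell}$ and settles the case of odd genus. In Section 2 we compute the ratios $h_I$. Section 3 proves the theorem when the Koszul matrix is not skew-symmetric, and Section 4 when it is.

\section{Limits of syzygies of torsion bundles}

\subsection{Koszul cohomology} Throughout the paper we set
$$n:=\Bigl\lfloor\frac{g-1}2\Bigr\rfloor,\qquad \mu:=k+1\in\{2,\ldots,\ell-1\},\qquad B:=K_C\otimes\eta^{\otimes\mu}.$$
The space $\cR_{g,\ell}$ is irreducible, and $b_{p,q}$ always refers to its general point. There $L$ is globally generated: a base point would give a cover $C\to\mathbb P^1$ of degree $\ell$ with two points of total ramification, and such covers depend on only $2g-1$ moduli.

Let $M_L$ be the kernel of $H^0(L)\otimes\OO_C\to L$. Since $H^0(\eta^{\otimes k})=H^1(B)=0$, only the rows $q=1,2$ of the Betti table are non-zero. As in \cite[\S2]{CEFS},
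$$b_{p,1}=h^0\Bigl(\bigwedge^pM_L\otimes B\Bigr),\qquad b_{p-1,2}=h^1\Bigl(\bigwedge^pM_L\otimes B\Bigr),$$
\begin{equation}\label{euler}
b_{p,1}-b_{p-1,2}=(g-1)\binom{g-2}p\Bigl(1-\frac{2p}{g-2}\Bigr).
\end{equation}
We shall prove the following statement.

\begin{theorem}\label{bound}
If $g=2n+2$, $\ell=2k+1$ and $n\geq2$ is a power of $2$, then $b_{n,1}\leq1$. In all other cases $b_{n,1}=0$.
\end{theorem}

This implies Theorem \ref{main}. Indeed, $b_{n,1}\leq1$ forces $b_{p,1}=0$ for $p>n$, since a single non-zero element of a free module satisfies no relation. By Serre duality, the number $b_{p-1,2}$ for the exponent $k$ equals the number $b_{g-2-p,1}$ for the exponent $\ell-1-k$. Hence the only diagonal that can have two non-zero entries is that of $b_{n,1}=b_{n-1,2}$ in the exceptional case. There $b_{n,1}\geq1$ by the result of \cite[\S4]{CEFS} recalled in the introduction.

\subsection{Degeneration to genus two} Let $Y$ be an integral curve of arithmetic genus $2$ with at most nodes. Choose distinct smooth points $P_i,Q_i\in Y$ for $0\leq i\leq g-3$, and a line bundle $\gamma$ with
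\begin{equation}\label{level}
\gamma^{\otimes\ell}\cong\OO_Y\Bigl(\sum_i(Q_i-P_i)\Bigr).
\end{equation}
Put $L_Y:=\omega_Y(\sum P_i)\otimes\gamma$, $B_Y:=\omega_Y(\sum P_i)\otimes\gamma^{\otimes\mu}$ and $V:=H^0(Y,L_Y)$. For a smooth point $x\in Y$, let $\iota_x$ denote contraction of $\bigwedge^nV$ with evaluation at $x$.

\begin{proposition}\label{limit}
The number $b_{n,1}$ is at most the dimension of the space of all $\Phi\in\bigwedge^nV\otimes H^0(Y,B_Y)$ such that
\begin{equation}\label{conditions}
\iota_x\Phi(x)=0\ \text{ for all smooth }x\in Y,\qquad \iota_{P_i}\Phi(Q_i)=0\ \text{ for all }i.
\end{equation}
\end{proposition}

\begin{proof}
We use twisted curves, see \cite{ACV} and \cite[\S1]{CEFS}. Add a stabilizer of order $\ell$ at each $P_i$ and $Q_i$, and consider the line bundle $\gamma\otimes\OO\bigl(\frac1\ell\sum(P_i-Q_i)\bigr)$. Its $\ell$th power is trivial by (\ref{level}). Gluing $P_i$ to $Q_i$ compatibly with a trivialization gives a balanced twisted curve of genus $g$ with a faithful $\ell$th root $\eta$ of $\OO$. We smooth this pair over $\CC[[\tau]]$, with local equation $uv=\tau$ at each new node. The generic fibre is a smooth level $\ell$ curve.

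Let $1\leq j\leq\ell-1$. On the central fibre, $\omega\otimes\eta^{\otimes j}$ has the same cohomology as the line bundle $\omega_Y(\sum P_i)\otimes\gamma^{\otimes j}$, whose $H^1$ vanishes. So its sections on the family form a free $\CC[[\tau]]$-module $\mathcal V_j$. The reductions of $\mathcal V_1$ and $\mathcal V_\mu$ are $V$ and $H^0(B_Y)$. The kernel of the Koszul map
$$\bigwedge^n\mathcal V_1\otimes\mathcal V_\mu\longrightarrow\bigwedge^{n-1}\mathcal V_1\otimes H^0\bigl(\omega^{\otimes2}\otimes\eta^{\otimes(\mu+1)}\bigr)$$
is saturated and has rank at least $b_{n,1}$. Its reduction modulo $\tau$ satisfies the first condition in (\ref{conditions}).

For the second condition we work at the $i$th node, with $u$ the coordinate on the branch through $P_i$. An element of $\mathcal V_j$ is locally a series in the monomials $u^\alpha v^\beta$ with $\alpha-\beta\equiv j\bmod\ell$. The values of its reduction at $P_i$ and $Q_i$ are the coefficients of $u^j$ and $v^{\ell-j}$. Take $f\in\mathcal V_1$ and $f'\in\mathcal V_\mu$. Since $\mu\geq2$, the only monomial of $f$ that can divide $uv^{\ell-\mu}$ is $u$. Therefore the coefficient of $uv^{\ell-\mu}$ in $ff'$ is $f(P_i)f'(Q_i)$. Taking this coefficient in the Koszul map gives $\iota_{P_i}\Phi(Q_i)=0$.
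\end{proof}

Assume now that $\gamma\not\cong\OO_Y$. Then $H^0(L_Y(-\sum P_i))=H^0(\omega_Y\otimes\gamma)$ is a line in $V$. The quotient $W$ of $V$ by this line has a basis $e_0,\ldots,e_{g-3}$ dual to the evaluations at the $P_i$. Let $\cP$ be the set of $n$-element subsets of $\{0,\ldots,g-3\}$. For $I\in\cP$, write $I^c$ for the complement and $e_I$ for the wedge product in increasing order.

If $\Phi$ satisfies (\ref{conditions}), its image in $\bigwedge^nW\otimes H^0(B_Y)$ has the form
\begin{equation}\label{components}
\sum_{I\in\cP}e_I\otimes\Phi_I,\qquad \Phi_I\in H^0(Y,B_I),\qquad B_I:=B_Y\Bigl(-\sum_{i\in I}(P_i+Q_i)\Bigr).
\end{equation}
This image determines $\Phi$, because for general $x$ the space $H^0(L_Y(-x))$ maps isomorphically to $W$.

\begin{proof}[Proof of Theorem \ref{bound} in odd genus]
Take $Y$ smooth and the points $P_i,Q_i$ general. Each $B_I$ has degree $1$, and
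$$B_I^{\otimes\ell}\cong\omega_Y^{\otimes\ell}\Bigl(\sum_{i\notin I}\bigl((\ell-\mu)P_i+\mu Q_i\bigr)-\sum_{i\in I}\bigl(\mu P_i+(\ell-\mu)Q_i\bigr)\Bigr)$$
is a general point of $\mathrm{Pic}^\ell(Y)$. So $B_I$ is not effective, and $\Phi=0$.
\end{proof}

\subsection{Pairs of cycles} From now on $g=2n+2$, and we identify the index set with $\ZZ/2n$. Let $Z\subset\bigwedge^nW$ be the space of simplicial cycles, that is, the kernel of contraction with $\sum e_i^*$. For $h\in(\CC^*)^{\cP}$ define
$$\cN(h):=\bigl\{(F,F')\in Z\oplus Z: F_I=h_IF'_I\ \text{ for all }I\in\cP\bigr\}.$$
Its dimension is upper semicontinuous in $h$, and does not change when all $h_I$ are multiplied by the same constant.

Suppose that $\omega_Y\otimes\gamma=\OO_Y(p_1+p_2)$, where $p_1,p_2$ are distinct smooth points different from the $P_i$ and $Q_i$. Let $\omega_\nu$ be a non-zero canonical form vanishing at $p_\nu$. It does not vanish at the other point, since $\gamma\not\cong\OO_Y$.

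\begin{proposition}\label{cycles}
Assume that no $\omega_\nu(P_i)$ is zero, and that each $H^0(B_I)\subset H^0(B_Y)$ is spanned by a section $\varphi_I$ vanishing at neither $p_1$ nor $p_2$. Set
\begin{equation}\label{ratio}
h_I:=\frac{\varphi_I(p_1)}{\varphi_I(p_2)}\prod_{i\in I}\frac{\omega_2}{\omega_1}(P_i).
\end{equation}
Then $b_{n,1}\leq\dim\cN(h)$. If $\ell=2k+1$, the product $h_Ih_{I^c}$ is independent of $I$.
\end{proposition}

\begin{proof}
View $V$ as the space of functions with poles bounded by $\sum P_i+p_1+p_2$. Apply the residue theorem to $f\omega_2$ for $f\in V$. It shows that evaluation at $p_1$ is a non-zero multiple of $\sum\omega_2(P_i)e_i^*$. Likewise, evaluation at $p_2$ is a non-zero multiple of $\sum\omega_1(P_i)e_i^*$. So (\ref{conditions}) at $x=p_1,p_2$ implies that
$$F_I=\Phi_I(p_1)\prod_{i\in I}\omega_2(P_i),\qquad F'_I=\Phi_I(p_2)\prod_{i\in I}\omega_1(P_i)$$
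are the coefficients of two cycles. The pair $(F,F')$ lies in $\cN(h)$ and determines $\Phi$.

If $\ell=2k+1$, then $2\mu=\ell+1$, and (\ref{level}) gives $B_Y^{\otimes2}(-\sum(P_i+Q_i))\cong\omega_Y(p_1+p_2)$. Under this fixed isomorphism, $\varphi_I\varphi_{I^c}$ is a form with opposite residues at $p_1$ and $p_2$. This proves the last assertion.
\end{proof}

\section{A degeneration of the curve of genus two}

\subsection{The parameters} Put $e:=2k+1-\ell$, $I_+:=\{0,\ldots,n-1\}$ and $I_-:=I_+^c$. For $I\in\cP$ define
$$s(I):=\sum_{i\in I}i-\frac{n^2}2\ \in\ \mathbb R/2n\ZZ.$$
We call $I$ \emph{critical} if $s(I)\in\{0,n\}$. For odd $n$ there are no critical sets.

For $i\in I_+$ set $w_i=w_{i+n}:=(i+\frac34)/n$. Define
\begin{equation}\label{weight}
w(I):=\sum_{i\in I}w_i-\sum_{i\in I_+}w_i+\frac12=\frac1n\Bigl(\sum_{i\in I}i-\frac{n^2}2\Bigr)-|I\cap I_-|+1,
\end{equation}
where indices are taken in $\{0,\ldots,2n-1\}$, and let $\kappa(I):=\lceil w(I)\rceil$. Then $I$ is critical if and only if $w(I)\in\ZZ$. Moreover $w(I)+w(I^c)=1$ and $w(I_\pm)=\frac12$.

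Let $T$ be the variety of tuples $(c,u_0,\ldots,u_{2n-1},m_0,\ldots,m_{2n-1},M)$ of non-zero complex numbers satisfying
\begin{equation}\label{torus}
u_{n-1}=1,\qquad u_{I_+}=c^{\ell-1}u_{I_-},\qquad M^2\prod_im_i=(-1)^{e+1}c^{e-1}.
\end{equation}
Here $u_I:=\prod_{i\in I}u_i$, and similarly for $m_I$. Solving for $u_{2n-1}$ and $m_0$ shows that $T$ is irreducible. On $T$ we have the functions
$$t_I:=c^{\kappa(I)-\mu}\frac{u_I}{u_{I_-}},\qquad r_I:=-Mm_I\,\frac{1-ct_I}{1-t_I}.$$

\begin{lemma}\label{characters}
Fix $c$, not a root of unity, and regard the $t_I$ as functions of $u$. Then $t_{I_\pm}$ are constants different from $1$, and all other $t_I$ are non-constant. If $I,J\neq I_\pm$ and $J\neq I,I^c$, then a level set of $t_I$ and a level set of $t_J$ have no common component.
\end{lemma}

\begin{proof}
We have $t_{I_-}=c^{1-\mu}$ and $t_{I_+}=c^{\ell-\mu}$. Let $\varepsilon_I$ be the vector with entries $1$ on $I$ and $-1$ on $I^c$. The point $u$ ranges over a translate of a torus, whose rational characters are the vectors with sum zero modulo $\varepsilon_{I_+}$. The character of $t_I$ is the class of $\frac12\varepsilon_I$, which is non-zero for $I\neq I_\pm$.

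If $J\neq I_\pm$, the coordinates of $\varepsilon_J$ and $\varepsilon_{I_+}$ realize all four pairs of signs. So a linear combination of these two vectors has all entries $\pm1$ only if it is $\pm\varepsilon_J$ or $\pm\varepsilon_{I_+}$. Hence the characters of $t_I$ and $t_J$ are linearly independent.
\end{proof}

\subsection{The ratios}

\begin{proposition}\label{formula}
For a general point of $T$ there is a holomorphic map $z\mapsto h(z)\in(\CC^*)^{\cP}$, defined near $z=0$, with the following properties.
\begin{enumerate}
\item $b_{n,1}\leq\dim\cN(h(z))$ for all small $z$.
\item We have
$$h_I(0)=\begin{cases}\ \ \,1&\text{if }s(I)\in(0,n),\\ -1&\text{if }s(I)\in(n,2n),\\ -(1+\rho_I)/(1-\rho_I)&\text{if }s(I)=0,\\ \ \ \,(1+\rho_I)/(1-\rho_I)&\text{if }s(I)=n,\end{cases}$$
where $\rho_I=0$, $r_I$ or $\infty$ according as $e<0$, $e=0$ or $e>0$.
\item Suppose that $e=0$ and $n$ is even. Then $h_I(z)h_{I^c}(z)=1$ for all $I$. There are constants $\lambda,\lambda_i$ such that for all non-critical $I$,
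\begin{equation}\label{delta}
\delta_I:=\frac{h_I'(0)}{2h_I(0)}=\lambda+\sum_{i\in I}\lambda_i+\frac{c^{-1}-1}{1-t_I}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We fix a small $z\neq0$, construct data as in Section 1 depending on a real parameter $q>0$, and let $q\to0$.

\vskip 3pt
\noindent\emph{Step 1: the curve.} Let $\theta(x):=\prod_{j\geq0}(1-q^jx)(1-q^{j+1}/x)$, so that $\theta(qx)=\theta(1/x)=-x^{-1}\theta(x)$. As $q\to0$ we have $\theta(x)\to1-x$, and $\theta(q^wx)\to1$ for $0<w<1$. By the functional equation, for any real $w$,
\begin{equation}\label{asymptotic}
\theta(q^{-w}x)\ \sim\ \begin{cases}x^{\lceil w\rceil}&\text{if }w\notin\ZZ,\\ x^w(1-x)&\text{if }w\in\ZZ.\end{cases}
\end{equation}
Here $\sim$ means locally uniform convergence on $\CC^*$, after division by a factor depending only on $q$ and $w$.

Let $Y$ be the elliptic curve $\CC^*/q^\ZZ$ with the points $1$ and $c$ identified. The canonical form on $Y$ vanishing at $p$ is
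$$\frac{\theta(x/p)\,\theta(xp/c)}{\theta(x)\,\theta(x/c)}\,\frac{dx}x.$$
Fix a general canonical divisor $k_1+k_2$ with $k_1k_2=c$. Set $p_1:=z$, $p_2:=-z$, $\zeta:=p_1p_2/c=-z^2/c$ and $\gamma:=\OO_Y(p_1+p_2-k_1-k_2)$. We discard the discrete set of $q$ with $\zeta\in q^\ZZ$, so that $\gamma\not\cong\OO_Y$. Put
$$H(x):=\frac{\theta(x/p_1)\,\theta(x/p_2)}{\theta(x/k_1)\,\theta(x/k_2)}.$$
The values of $\theta(x/k_1)\theta(x/k_2)$ at $x=c$ and $x=1$ have ratio $c$. Therefore
$$\frac{H(c)}{H(1)}\longrightarrow G:=\frac{c^2-z^2}{c(1-z^2)}=c+O(z^2).$$

\vskip 3pt
\noindent\emph{Step 2: the points.} Put $\tilde u_{2n-1}:=(c/G)^\ell u_{2n-1}$, and $\tilde u_i:=u_i$ for the other indices. For $i\neq n-1$ define $y_i\in\CC^*$ by $(y_i-c)/(y_i-1)=\tilde u_i$. Let $y_{n-1}:=q^{-1/2}y$, with $y$ to be chosen. Set
$$(P_i,Q_i):=\begin{cases}(q^{-w_i}m_i/y_i,\ y_i)&\text{for }i\in I_+,\\ (y_i,\ q^{-w_i}m_i/y_i)&\text{for }i\in I_-.\end{cases}$$
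Each of these points, other than the $y_i$ with $i\neq n-1$, is a constant times $q^{-w}$ with $0<w<1$. Define
$$\Pi_I:=\frac{\prod_{i\in I}P_iQ_i}{c\,\zeta^\mu\prod_iP_i}.$$
There is a unique $y\in\CC^*$, independent of $q$, such that
\begin{equation}\label{Pi}
\Pi_I=q^{-w(I)}Mm_Iz^{-e-1}\quad\text{for all }I\in\cP.
\end{equation}
The last equation of (\ref{torus}) then gives
$$q\prod_i\frac{Q_i}{P_i}=M^2\Bigl(\prod_im_i\Bigr)c^2z^{-2e-2}\zeta^{2\mu}=\zeta^{2\mu-e-1}=\zeta^\ell.$$
Hence the function $E(x):=xH(x)^{-\ell}\prod_i\theta(x/Q_i)/\theta(x/P_i)$ is invariant under $x\mapsto qx$. The relation (\ref{level}) holds as soon as $E(c)=E(1)$.

As $q\to0$, the ratio $E(c)/E(1)$ tends to $cG^{-\ell}\tilde u_{I_+}/\tilde u_{I_-}=1$. Let $y_{2n-1}$ vary, adjusting $y$ so that (\ref{Pi}) is preserved. The convergence is locally uniform in $y_{2n-1}$, and the limit is non-constant. By Hurwitz's theorem, a change of $y_{2n-1}$ tending to zero with $q$ achieves $E(c)=E(1)$. We make this change; it affects none of the limits below. For general parameters and small $z$ and $q$, all the marked points are distinct smooth points of $Y$.

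\vskip 3pt
\noindent\emph{Step 3: the sections.} Represent $B_Y$ by the divisor $\sum P_i+\mu(p_1+p_2)-(\mu-1)(k_1+k_2)$, and put
$$\Theta_I(x):=\frac{\prod_{i\in I}\theta(x/P_i)\,\theta(x/Q_i)}{H(x)^\mu\,\theta(x/k_1)\,\theta(x/k_2)\prod_i\theta(x/P_i)}.$$
The sections of the pull-back of $B_I$ to $\CC^*/q^\ZZ$ are the functions $\Theta_I\psi$, where $\psi$ is holomorphic on $\CC^*$ and $\psi(qx)=\Pi_I^{-1}x^{-2}\psi(x)$. Such a section descends to $Y$ when its values at $1$ and $c$ agree.

By (\ref{asymptotic}) and (\ref{Pi}), we have $\theta(c\Pi_I)\neq0$. So $\theta(x)\theta(\Pi_Ix)$ and $\theta(x/c)\theta(c\Pi_Ix)$ form a basis for the functions $\psi$. Comparing values at $1$ and $c$, we find that $H^0(Y,B_I)$ is spanned by $\varphi_I=\Theta_I\psi_I$, where
$$\psi_I(x)=\theta(x)\,\theta(\Pi_Ix)-c\,\frac{\Theta_I(c)}{\Theta_I(1)}\,\theta(x/c)\,\theta(c\Pi_Ix).$$
As $q\to0$,
$$c^{\kappa(I)+1}\frac{\Theta_I(c)}{\Theta_I(1)}\longrightarrow\tilde t_I:=c^{\kappa(I)}G^{-\mu}\frac{\tilde u_I}{\tilde u_{I_-}}=t_I+O(z^2).$$
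By (\ref{asymptotic}), a multiple of $\psi_I$ therefore tends to $x^{\kappa(I)}\Psi_I(x)$, where
$$\Psi_I(x)=(1-x)-\tilde t_I(1-x/c)$$
if $I$ is not critical, and
$$\Psi_I(x)=(1-x)\bigl(1-Mm_Iz^{-e-1}x\bigr)-\tilde t_I(1-x/c)\bigl(1-cMm_Iz^{-e-1}x\bigr)$$
if $I$ is critical.

In (\ref{ratio}), an index $i\in I$ contributes the further factor
$$\frac{\theta(p_1/P_i)\,\theta(p_1/Q_i)}{\theta(p_2/P_i)\,\theta(p_2/Q_i)}\cdot\frac{\theta(P_i/p_2)\,\theta(P_ip_2/c)}{\theta(P_i/p_1)\,\theta(P_ip_1/c)}.$$
For $i\in I_+$ the second fraction tends to $1$, by (\ref{asymptotic}). The limit $\chi_i$ of the whole factor is $1$ for $i=n-1$, and otherwise
$$\chi_i=\frac{y_i-z}{y_i+z}\quad(i\in I_+),\qquad\chi_i=-\frac{c+y_iz}{c-y_iz}\quad(i\in I_-).$$

\vskip 3pt
\noindent\emph{Step 4: conclusion.} By Lemma \ref{characters} and generality, $\Psi_I(\pm z)\neq0$. So Proposition \ref{cycles} applies for small $q$. Up to a common factor, the numbers (\ref{ratio}) tend to
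\begin{equation}\label{hz}
h_I(z):=(-1)^{\kappa(I)}\,\frac{\Psi_I(z)}{\Psi_I(-z)}\prod_{i\in I}\chi_i.
\end{equation}

At $z=0$, the sign $(-1)^{\kappa(I)}\prod_{i\in I}\chi_i=(-1)^{\kappa(I)+|I\cap I_-|}$ is $1$ for $s(I)\in(0,n]$ and $-1$ for $s(I)\in(n,2n]$, by (\ref{weight}). The ratio $\Psi_I(z)/\Psi_I(-z)$ tends to $1$ if $I$ is not critical, and to $(1+\rho_I)/(1-\rho_I)$ if $I$ is critical. This gives (2), and (1) follows by semicontinuity.

Finally let $e=0$ and let $n$ be even. By Proposition \ref{cycles}, the product $h_I(z)h_{I^c}(z)$ does not depend on $I$. Since $s(I^c)=n-s(I)$, taking $I=I_+$ shows that its value at $z=0$ is $1$. We divide all $h_I(z)$ by the square root of this product which equals $1$ at $z=0$. This preserves (1) and (2), and adds the same constant to all $\delta_I$. For non-critical $I$, the ratio $\Psi_I(z)/\Psi_I(-z)$ contributes
$$-\frac{1-t_I/c}{1-t_I}=-c^{-1}+\frac{c^{-1}-1}{1-t_I}$$
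to $\delta_I$, and the $\chi_i$ contribute the constants $\lambda_i$. This proves (3).
\end{proof}

\section{Cycles in sum complexes}

We say that $f=\sum f_Ie_I$ is \emph{supported} on a subset of $\mathbb R/2n\ZZ$ if that subset contains $s(I)$ whenever $f_I\neq0$. Let $\sigma$ be the shift $e_i\mapsto e_{i+1}$ on $W$; we use the same letter for the induced map on $\bigwedge^nW$. Let $D:=\bigwedge^n(1-\sigma)$, so that
$$De_J=\bigwedge_{i\in J}(e_i-e_{i+1})\in Z.$$

\begin{lemma}\label{arc}
(1) A cycle supported on $n$ consecutive values $s_0,\ldots,s_0+n-1$ is zero.

\noindent(2) The cycles supported on $s_0,\ldots,s_0+n$ are the elements $D\alpha$ with $\alpha$ supported on $s_0$. The components of $D\alpha$ at $s_0$ and $s_0+n$ are $\alpha$ and $(-1)^n\sigma\alpha$.
\end{lemma}

\begin{proof}
For distinct $2n$th roots of unity $\xi_1,\ldots,\xi_n$, put
$$\hat f(\xi_1,\ldots,\xi_n):=\sum_If_I\det(\xi_j^{\,i})_{1\leq j\leq n,\ i\in I}.$$
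These numbers determine $f$, because the functionals $e_i\mapsto\xi^i$ form a basis of $W^\vee$. If $f$ is a cycle, then $\hat f$ vanishes whenever some $\xi_j$ equals $1$.

Under the hypothesis of (1), the function $x\mapsto\hat f(x\xi_1,\ldots,x\xi_n)$ on the $2n$th roots of unity is a power of $x$ times a polynomial of degree less than $n$. It vanishes at the $n$ points $\xi_j^{-1}$, so it is zero. Thus $f=0$.

The description of $D\alpha$ in (2) follows by expanding the wedge product. If a cycle $f$ is supported on $s_0,\ldots,s_0+n$ and has component $\alpha$ at $s_0$, then $f-D\alpha=0$ by (1).
\end{proof}

We change coordinates on $\bigwedge^nW\oplus\bigwedge^nW$ by setting $f^\pm:=F\pm F'$. Then $\cN(h(z))=\LL(z)\cap(Z\oplus Z)$, where
$$\LL(z):=\bigl\{(f^+,f^-):(h_I(z)-1)f^+_I=(h_I(z)+1)f^-_I\ \text{ for all }I\bigr\}.$$
By Proposition \ref{formula}(2), a pair lies in $\LL(0)$ exactly when $f^+$ is supported on $[0,n]$, $f^-$ is supported on $[n,2n]$, and
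\begin{equation}\label{ends}
f^+_I=\rho_If^-_I\ \text{ if }s(I)=0,\qquad f^-_I=\rho_If^+_I\ \text{ if }s(I)=n.
\end{equation}
For $\rho_I=\infty$, this means that the coefficient on the right is zero.

\begin{proof}[Proof of Theorem \ref{bound} when $n$ is odd or $\ell\neq2k+1$]
If $n$ is odd, then $s$ takes values in $\frac12+\ZZ$, and each of the two arcs contains $n$ such values. If $n$ is even and $e\neq0$, then all $\rho_I$ are $0$ or all are $\infty$, so (\ref{ends}) removes one endpoint from each arc. In both cases $\cN(h(0))=0$ by Lemma \ref{arc}(1).
\end{proof}

\section{The self-dual module in genus $g\equiv2\bmod4$}

In this section $\ell=2k+1$ and $n$ is even. We write $n=Rd$, with $d$ odd and $R\geq2$ a power of $2$. By an \emph{orbit} we mean an orbit of $\ZZ/2n$ acting on $\cP$ by translation. Set
$$\cS:=\{J\in\cP:J+d=J^c\}.$$
A member of $\cS$ is a union of residue classes modulo $2d$, containing exactly one class from each pair $\{j,j+d\}$. Each class has $R$ elements. The orbits in $\cS$ are the necklaces of the introduction.

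\subsection{The limiting syzygies}

\begin{proposition}\label{kernel}
For a general point of $T$, the space $\cN(h(0))$ has a basis $f_O=(f_O^+,f_O^-)$ indexed by the orbits $O\subset\cS$. Here
$$f^+_O=\sum_{J\in O,\ s(J)=0}v_J\,De_J,\qquad f^-_O=\sum_{J\in O,\ s(J)=n}v_J\,De_J,$$
and each $v_J$ is, up to sign, a product of numbers $r_I$ with $I\in O$.
\end{proposition}

\begin{proof}
By Lemma \ref{arc}(2), an element of $\cN(h(0))$ has the form $(D\alpha^+,D\alpha^-)$, with $\alpha^+$ supported on $0$ and $\alpha^-$ supported on $n$. For $v:=\alpha^++\alpha^-$, the equations (\ref{ends}) read
$$v_I=r_I\,(\sigma v)_I\quad\text{for all critical }I.$$
They decouple over the orbits $O$ of critical sets.

We have $\sigma e_I=-e_{I+1}$ if $2n-1\in I$, and $\sigma e_I=e_{I+1}$ otherwise. Exactly half the members of an orbit contain $2n-1$. So $O$ carries a non-zero solution if and only if
\begin{equation}\label{monodromy}
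\prod_{I\in O}r_I=(-1)^{|O|/2},
\end{equation}
and that solution is then unique up to a scalar and of the stated form.

Suppose that $O$ is not closed under complements, and fix $I\in O$. By Lemma \ref{characters}, the pole of $r_I$ along $t_I=1$ is not cancelled by any factor of the product in (\ref{monodromy}). So (\ref{monodromy}) fails at a general point of $T$.

For critical $I$ we have $\kappa(I)+\kappa(I^c)=1$. Then (\ref{torus}) gives $t_It_{I^c}=c^{-1}$ and $M^2m_Im_{I^c}=-c^{-1}$, whence $r_Ir_{I^c}=-1$. So (\ref{monodromy}) holds if $O$ is closed under complements.

It remains to list the critical sets $I$ with $I^c=I+j$ for some $j$. For any set with $I^c=I+j$ we have $n-s(I)=s(I)+nj$. Hence such a set is critical exactly when $j$ is odd. In that case let $d':=\gcd(j,n)$, a divisor of $d$. The set $I$ is invariant under translation by $2d'$, and $j\equiv d\bmod2d'$. So $I\in\cS$.
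\end{proof}

If $n$ is a power of $2$, then $d=1$ and $\cS$ is a single orbit, consisting of the even and the odd residues. So $b_{n,1}\leq1$, which proves Theorem \ref{bound} in the exceptional case. From now on $d\geq3$.

\subsection{The first-order obstruction} Identify $\bigwedge^{2n}W$ with $\CC$. Since $n$ is even, the bilinear form
$$\Omega(f,\bar f):=f^+\wedge\bar f^-+f^-\wedge\bar f^+=2\bigl(F\wedge\bar F-F'\wedge\bar F'\bigr)$$
in two pairs $f$ and $\bar f$ is symmetric. The subspace $Z\oplus Z$ is isotropic, because $Z$ is the $n$th exterior power of a hyperplane of $W$. Each $\LL(z)$ is isotropic, because $h_Ih_{I^c}=1$.

Given $f,\bar f\in\LL(0)$, extend $f$ to a holomorphic family $f(z)\in\LL(z)$ and set
$$\beta(f,\bar f):=\Omega\Bigl(\frac{df}{dz}(0),\bar f\Bigr).$$
This does not depend on the extension. Differentiating $\Omega(f(z),f(z))=0$ shows that $\beta$ is alternating.

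Suppose that $b_{n,1}\neq0$. By Proposition \ref{formula}(1), there is a holomorphic family $f(z)\in\cN(h(z))$ with $f(0)\neq0$. Its derivative lies in $Z\oplus Z$, so $f(0)$ is in the radical of the restriction of $\beta$ to $\cN(h(0))$. It is therefore enough to prove that the matrix $\bigl(\beta(f_O,f_{O'})\bigr)$ is invertible at a general point of $T$.

For a function $\phi$ on $\cP$ and $J,J'\in\cS$, put
$$[J,J']_\phi:=\sum_I\phi(I)\,(De_J)_I\,(De_{J'})_{I^c}\ e_I\wedge e_{I^c}.$$
We compute $\beta$ by extending each component $(f_I^+,f_I^-)$ separately. At a non-critical $I$ the derivative can be taken to be $\delta_I\cdot(f^-_I,f^+_I)$. The only critical sets occurring in $De_J$ are $J$ and $J+1$, and the orbits in $\cS$ are closed under complements. So for $O\neq O'$ critical sets contribute nothing, and
\begin{equation}\label{entries}
\beta(f_O,f_{O'})=\sum_{\substack{J\in O,\ J'\in O'\\ s(J)=s(J')}}v_Jv_{J'}\,[J,J']_\delta.
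\end{equation}

Think of $i\in\ZZ/2n$ also as the edge of a polygon joining the vertices $i$ and $i+1$. A term of $[J,J']_\phi$ is a choice of one endpoint for each edge of $J$ and each edge of $J'$, such that every vertex is chosen once. The set $I$ consists of the vertices chosen by $J$. Call the edges in $J\cap J'$ \emph{double}. We have the following rule:
\begin{quote}
$(*)$\quad Exchanging the two choices on a double edge $i$ reverses the sign of the term, and exchanges $i$ and $i+1$ between $I$ and $I^c$.
\end{quote}

In (\ref{entries}) we have $J'\neq J^c$. So $J\cap J'$ is a non-empty union of classes modulo $2d$, and there are at least $R\geq2$ double edges. Applying $(*)$ to two of them shows that the part $\lambda+\sum_{i\in I}\lambda_i$ of (\ref{delta}) contributes zero. Thus
$$\beta(f_O,f_{O'})=(c^{-1}-1)\,\Delta(O,O'),$$
where $\Delta(O,O)=0$, and for $O\neq O'$ the entry $\Delta(O,O')$ is the sum (\ref{entries}) with $\delta_I$ replaced by $\phi(I):=1/(1-t_I)$.

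The entries of $\Delta$ are rational functions on the irreducible variety $T$. It suffices to find one point of $T$ at which $\Delta$ is regular and invertible. This point need not correspond to a curve.

\subsection{Reduction to the cube} For $j\in\ZZ/d$ and $J\in\cS$, let $\tau_jJ\in\cS$ be the symmetric difference of $J$ and the residue class of $j$ modulo $d$. These commuting involutions make $\cS$ the vertex set of a $d$-dimensional cube. For orbits $O,O'\subset\cS$ set
$$N(O,O'):=\#\{J\in O:\ -1\in J,\ \tau_{-1}J\in O'\}.$$

\begin{proposition}\label{special}
There is a point of $T$ at which $\Delta$ is regular and equals a non-zero constant times an integer matrix congruent to $N$ modulo $2$.
\end{proposition}

\begin{proof}
Take $c=1$, $M=1$, $m_0=-1$ and $m_i=1$ for $i\neq0$. Divide the vertices into the $R$ intervals $[2dj,2dj+2d-1]$, for $0\leq j<R$. Choose distinct real numbers $X_j$, close to $-1$ for $j<R/2$ and close to $1$ for $j\geq R/2$. With indices modulo $R$, put
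$$Y_j:=X_{j+1}-X_j,\qquad X:=2d\Bigl(\sum_{j\geq R/2}X_j-\sum_{j<R/2}X_j\Bigr).$$
Let $\log u_i:=X_j$ on the $j$th interval, except that $\log u_d:=X_0+X$. Then $u_{I_+}=u_{I_-}$. After a common rescaling of the $u_i$, which does not affect the $t_I$, we obtain a point of $T$. At this point
$$\log t_I=\frac12\Bigl(\sum_{i\in I}\log u_i-\sum_{i\notin I}\log u_i\Bigr).$$

A set $J\in\cS$ has $d$ elements in each interval. A set $I$ occurring in $De_J$ arises from $J$ by moving some elements one step forward. Hence
\begin{equation}\label{logt}
\log t_I=\pm\frac X2+\sum_j\epsilon_jY_j,\qquad\epsilon_j\in\{0,1\},
\end{equation}
where the sign is $+$ exactly when $d\in I$, and $\epsilon_j=1$ when an element leaves the $j$th interval. The number $X/2$ is close to $n\geq6$, while $|\sum\epsilon_jY_j|<3$. So $t_I\neq1$ for all these sets, and $\Delta$ is regular at our point. Moreover $r_J=\pm1$, and hence $v_J=\pm1$, for all $J\in\cS$.

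Now let $J\in O$ and $J'\in O'$ with $O\neq O'$. By $(*)$, we have $[J,J']_\phi=0$ if $u_i=u_{i+1}$ for some double edge $i$. The edges with $u_i\neq u_{i+1}$ are those congruent to $-1$ modulo $2d$, together with $d-1$ and $d$. The last two lie in two further distinct classes, and every class has at least two elements. So $[J,J']_\phi$ can be non-zero only when $J\cap J'$ is the class of $-1$ modulo $2d$. Equivalently,
\begin{equation}\label{flip}
-1\in J\quad\text{and}\quad J'=(\tau_{-1}J)^c.
\end{equation}
Assume (\ref{flip}). The involution $\tau_{-1}$ moves $R$ elements by $d$ steps each, so it adds $n$ to $s$. Thus $s(J')=-s(J)=s(J)$, and the pair does occur in (\ref{entries}).

The edges congruent to $d-1$ modulo $2d$ lie in neither $J$ nor $J'$. They cut the polygon into $R$ paths, each with one double edge in the middle. On each path, the edges before the double edge must choose their first endpoint, and those after it their second endpoint. In particular $d\in I$ if and only if $d\in J$. The only freedom lies in the $R$ double edges. With $\phi_0(x):=1/(1-\exp x)$, we obtain from $(*)$ and (\ref{logt}) that $[J,J']_\phi$ is, up to sign, one of the two numbers
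$$A_\pm:=\sum_{\epsilon\in\{0,1\}^R}(-1)^{\sum\epsilon_j}\,\phi_0\Bigl(\pm\frac X2+\sum_j\epsilon_jY_j\Bigr).$$

Since $\phi_0(-x)=1-\phi_0(x)$, $\sum Y_j=0$ and $R$ is even, we have $A_-=-A_+$. By the mean value theorem, $A_+=\phi_0^{(R)}(x_0)\prod_jY_j$ for some $x_0>0$. This is non-zero, because $\phi_0(x)=-\sum_{\nu\geq1}\exp(-\nu x)$ for $x>0$.

As $O'$ is closed under complements, we conclude that for $O\neq O'$ the number $\Delta(O,O')/A_+$ is a sum of $N(O,O')$ terms $\pm1$. On the diagonal, $J\mapsto(\tau_{-1}J)^c$ is an involution of the set counted by $N(O,O)$. It has no fixed point, since $d>1$. So $N(O,O)$ is even, in agreement with $\Delta(O,O)=0$.
\end{proof}

\begin{lemma}\label{odd}
The determinant of $N$ is odd.
\end{lemma}

\begin{proof}
Translation by $1$ conjugates $\tau_j$ to $\tau_{j+1}$. So the operator $\mathsf A:=\sum_{j\in\ZZ/d}\tau_j$ preserves the lattice of translation invariant functions $\cS\to\ZZ$. The $\tau_j$ are commuting involutions, so
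$$\mathsf A^2\equiv d\cdot\mathrm{id}\equiv\mathrm{id}\pmod2.$$
Hence $\mathsf A$ has odd determinant on this lattice.

In the basis of characteristic functions of orbits, $\mathsf A$ has entries $a(O,O')=\#\{j:\tau_jJ\in O'\}$, for any $J\in O$. Count the pairs $(J,j)$ with $J\in O$ and $\tau_jJ\in O'$, using first translations and then complements. This gives
$$|O|\,a(O,O')=d\cdot\#\{J\in O:\tau_{-1}J\in O'\}=2d\,N(O,O').$$
The number $|O|$ is even and divides $2d$, so both $|O|/2$ and $d$ are odd. Therefore $N(O,O')\equiv a(O,O')\bmod2$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{bound}]
By Proposition \ref{special} and Lemma \ref{odd}, the matrix $\Delta$ is invertible at a general point of $T$. So $\beta$ is non-degenerate on $\cN(h(0))$, and $b_{n,1}=0$ for $d\geq3$. This completes the proof of Theorem \ref{bound}, and with it that of Theorem \ref{main}.
\end{proof}

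\end{document}
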